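\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{maintheorem}[Theorem]{Main Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{problem}[Theorem]{Problem}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cd}{codim}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\hdet}{hdet}
\newcommand{\C}{\mathbb C}

\title{The Shephard--Todd Classification\\ for Noncommutative Regular Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the finite groups that act with regular fixed ring on an Artin--Schelter regular algebra generated in degree one, under the standard noetherian, Auslander and Cohen--Macaulay hypotheses. Nothing is assumed about the Hilbert series or the degrees of the relations. The groups are exactly the direct products of complex reflection groups and mystic reflection groups. The algebra is free over its fixed ring, on a space of classical and mystic covariants.
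\end{abstract}

\section{Introduction}

The invariants of a finite group $G\subset\mathrm{GL}(V)$ in the symmetric algebra $S(V)$ form a regular ring precisely when $G$ is generated by complex reflections \cite{ST,Ch}, and Shephard and Todd listed these groups. In noncommutative algebra, the place of $S(V)$ is taken by the Artin--Schelter regular algebras. Kirkman, Kuzmanovich and Zhang \cite{KKZ1} call $G$ a \emph{reflection group} of such an algebra $A$ if $A^G$ has finite global dimension, and they ask for all such pairs $(A,G)$. The group-theoretic part of their question asks for the noncommutative Shephard--Todd list.

\begin{problem}\label{prob}
Find all finite groups $G\subset\mathrm{GL}(V)$ that are reflection groups of some regular algebra generated by $V$.
\end{problem}

For skew polynomial rings this was done in \cite{KKZ2}. One new family appears, the mystic reflection groups, which Bazlov and Berenstein found independently \cite{BB1}. In \cite{BB2} they matched each mystic group with a complex reflection group having the same invariants and an isomorphic group algebra. The matching was later explained by a cocycle twist \cite{BBJM}.

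Beyond skew polynomial rings, \cite{KKZ1,KKZ2} treat some individual algebras, and abelian groups acting on algebras with Hilbert series $(1-t)^{-n}$. For that Hilbert series, the trace of a quasi-reflection on $V$ can be read off from its trace series, and this determines its eigenvalues \cite[Theorem~3.1]{KKZ1}. For a general regular algebra the trace series has unknown extra factors, and the method does not apply. Kirkman's survey \cite[Section~1]{K} leaves open the possibility that such algebras have new kinds of reflections.

We solve Problem~\ref{prob} for arbitrary Hilbert series, under the homological hypotheses stated below. No new reflections occur in reflection groups, and no new groups occur. The proof attaches to each quasi-reflection a prime ideal of $A$, which replaces the reflecting hyperplane, and shows that the quasi-reflections sharing a prime generate a cyclic group.

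\section{Main results}\label{sect:main}

Throughout, $A=\C\oplus A_1\oplus A_2\oplus\cdots$ is a noetherian graded algebra generated by $V=A_1$, and $G$ is a finite group of graded automorphisms of $A$. We assume that $A$ is \emph{Auslander regular} and \emph{Cohen--Macaulay}. Writing $j(X)=\min\{q:\Ext^q_A(X,A)\ne0\}$, this means that $A$ has finite global and Gelfand--Kirillov dimensions and that, for each finitely generated left or right module $X\neq0$,
\begin{itemize}\itemsep=0pt
\item $j(X')\ge q$ for every submodule $X'$ of $\Ext_A^q(X,A)$;
\item $j(X)+\GK X=\GK A$.
\end{itemize}
Such an algebra is an Artin--Schelter regular domain \cite[Theorems~4.8 and~6.3]{Le}. Conversely, both conditions hold for every noetherian Artin--Schelter regular algebra satisfying a polynomial identity \cite{StZ}, and we know of no noetherian Artin--Schelter regular algebra for which they fail.

A \emph{root} of $g\in G$ is an eigenvector of $g$ in $V$ with eigenvalue different from $1$. We write $\mathbf i=\sqrt{-1}$. The following notions are modelled on \cite{KKZ1}.

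\begin{Definition}
An element $g\in G$ is a \emph{reflection of $A$} if $V=V^g\oplus\C x$ for a root $x$ with $xA=Ax$. It is a \emph{mystic reflection of $A$} if $V=V^g\oplus\C x\oplus\C y$ for roots $x,y$ with
\[
g(x)=\mathbf ix,\qquad g(y)=-\mathbf iy,\qquad x^2=y^2,\qquad xV^g=V^gx,\qquad yV^g=V^gy.
\]
\end{Definition}

\begin{Definition}
A \emph{block} is a triple $(G',V',S')$ of one of two kinds.
\begin{itemize}\itemsep=0pt
\item \emph{Classical}: $G'\subset\mathrm{GL}(V')$ is a nontrivial irreducible complex reflection group, and $S'=S(V')$.
\item \emph{Mystic}: $V'$ has a basis $x_1,\dots,x_n$ with $n\ge2$, the algebra $S'$ is generated by $V'$ with relations $x_ix_j=-x_jx_i$ for $i\neq j$, and
\[
G'=W_{\mathcal C,\mathcal C'}=\{w\in\mathcal C^n\rtimes\mathbb S_n:\det w\in\mathcal C'\}
\]
for finite groups $\mathcal C'\subseteq\mathcal C\subset\C^\times$ with $-1\in\mathcal C$.
\end{itemize}
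The \emph{partner} of a classical block is $G'$ itself. The partner of a mystic block is the complex reflection group $G(|\mathcal C|,[\mathcal C:\mathcal C'],n)$.
\end{Definition}

\begin{maintheorem}\label{thm:main}
The following are equivalent.
\begin{enumerate}\itemsep=0pt
\item[$(i)$] $A^G$ has finite global dimension.
\item[$(ii)$] $G$ is generated by reflections and mystic reflections of $A$.
\item[$(iii)$] There are blocks $(G_i,V_i,S_i)$ such that
\[
V=V^G\oplus V_1\oplus\dots\oplus V_l,\qquad G=G_1\times\dots\times G_l,
\]
where $G_i$ acts trivially on the summands other than $V_i$, $V_iA=AV_i$, and the inclusion $V_i\subset A$ extends to an algebra homomorphism $S_i\to A$.
\end{enumerate}
\end{maintheorem}

This solves Problem~\ref{prob}.

\begin{Corollary}\label{cor:list}
A finite subgroup of $\mathrm{GL}(V)$ is a reflection group of some algebra $A$ as above if and only if, as a linear group, it is a direct product of a complex reflection group and of groups $W_{\mathcal C,\mathcal C'}$.
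\end{Corollary}

Our second main result extends the correspondence of \cite{BB2} to all reflection groups. In the situation of $(iii)$, let $W$ be the product of the partners of the blocks. Let $C_i\subset S_i$ be a graded $G_i$-stable complement to the left ideal generated by the invariants of positive degree. We write $h_X(t)$ for the Hilbert series of $X$.

\begin{maintheorem}\label{thm:main2}
Let $G$ be a reflection group of $A$. Then multiplication
\[
C_1\otimes\dots\otimes C_l\otimes A^G\longrightarrow A
\]
is an isomorphism of graded $G$-modules and of right $A^G$-modules. Moreover $\C G\cong\C W$ as algebras, and if $d_1,\dots,d_s$ are the degrees of $W$, then
\[
h_{A^G}(t)=h_A(t)\prod_{i=1}^s\frac{1-t}{1-t^{d_i}},\qquad |G|=d_1\cdots d_s.
\]
\end{maintheorem}

The next statement was known for cubic algebras of dimension three \cite[Proposition~6.4]{KKZ1}.

\begin{Corollary}\label{cor:rigid}
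If $A$ has fewer than $\dim V-1$ linearly independent quadratic relations, then $A^G$ has infinite global dimension for every $G\neq1$.
\end{Corollary}

The main theorems rest on two results that hold for every $G$. Let $\Tr_X(g,t)$ be the graded trace of $g$ on $X$. Following \cite{KKZ1}, $g$ is a \emph{quasi-reflection} if $\Tr_A(g,t)/h_A(t)$ has a simple zero at $t=1$. We denote by $\hdet$ the homological determinant of \cite{JoZ}.

\begin{Theorem}\label{thm:qr}
Let $g\in G$ be a quasi-reflection, and let $x$ be a root of $g$ with eigenvalue $\zeta$.
\begin{enumerate}\itemsep=0pt
\item[$(a)$] $\hdet g\ne1$.
\item[$(b)$] Either $V=V^g\oplus\C x$ \textup{(type I)}, or $V=V^g\oplus\C x\oplus\C y$ for a root $y$ with eigenvalue $\zeta^{-1}$ \textup{(type II)}. In type \textup{II}, $\hdet g=-1$ and the order of $g$ is divisible by $4$. If this order is $4$, then $y^2\in\C x^2$.
\item[$(c)$] The annihilator $P_g$ of $A/xA$ does not depend on the root $x$. It is a prime ideal, and $\GK A/P_g=\GK A-1$.
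\end{enumerate}
\end{Theorem}

Part $(a)$ confirms \cite[Conjecture~1.3]{LZ} for the algebras considered here.

\begin{Theorem}\label{thm:cyclic}
Let $P$ be the prime of a quasi-reflection in $G$. The quasi-reflections $g\in G$ with $P_g=P$ generate a cyclic group, and one of them is a generator.
\end{Theorem}

\begin{Remark}
We show below that a reflection group is generated by quasi-reflections, and that each quasi-reflection in it is a reflection or a mystic reflection. For our algebras, this proves one direction of the conjecture in \cite[Section~1]{K}. We do not prove that an arbitrary quasi-reflection has one of these two forms, which is what the other direction requires.
\end{Remark}

Generation in degree one is essential to our proof, so we leave the following open.

\begin{problem}
Do further reflection groups occur for regular algebras with generators in several degrees?
\end{problem}

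\section{Proofs of results from Section~\ref{sect:main}}

Graded spaces are locally finite and bounded below. Modules over $A$ are graded right modules unless stated otherwise, and we suppress degree shifts where they play no role.

For a graded space $X$, write $\cd X\ge c$ if $h_X(t)=O\big((1-t)^ch_A(t)\big)$ as $t\to1^-$. Since we do not know that all our series are rational, we take limits along a fixed ultrafilter on $(0,1)$ converging to $1$. Put
\[
e_c(X)=\lim\frac{h_X(t)}{(1-t)^ch_A(t)},\qquad \tau_X(k)=\lim\frac{\Tr_X(k,t)}{(1-t)h_A(t)}.
\]
The first is defined when $\cd X\ge c$. The second is defined when $\cd X\ge1$ and $k$ lies in a finite group $\Gamma$ acting on $X$. Both are additive in exact sequences and unchanged by shifts. The function $\tau_X$ is a nonnegative combination of irreducible characters, in which the trivial character has coefficient $e_1(X^\Gamma)$. In particular $|\tau_X(k)|\le\tau_X(1)=e_1(X)$.

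If $\Gamma$ acts on $A$ by graded automorphisms and $X$ is a finitely generated equivariant module, put
\[
[X](k,t)=\sum_q(-1)^q\Tr_{\Tor^A_q(X,\C)}(k,t),\qquad F_k(t)=\frac{\Tr_A(k,t)}{h_A(t)}.
\]
Thus $[X]$ is a Laurent polynomial whose coefficients are virtual characters. Let $\theta$ be the character of $G$ on the one-dimensional space $\Ext^*_A(\C,A)$. Up to inversion, it is $\hdet$. The next two lemmas collect standard techniques from \cite{ATV,JiZ,JoZ} and are proved in the Appendix.

\begin{Lemma}\label{lem:ext}
Let $X$, $X'$ be finitely generated modules.
\begin{enumerate}\itemsep=0pt
\item[$(a)$] $\cd X=j(X)$. If $\cd X\ge c$, then $e_c(X)$ is an integer, which vanishes exactly when $\cd X>c$.
\item[$(b)$] $\cd\Ext^q_A(X,X')\ge\max(q,\cd X,\cd X')$.
\item[$(c)$] If $X'$ has projective dimension at most $p$ and $\cd X>p+q$, then $\Ext^q_A(X,X')=0$.
\item[$(d)$] If $X'$ has projective dimension at most $p$ and $e_p(X')=1$, then $X'$ is \emph{critical}: its nonzero submodules have codimension $p$, and its proper quotients have larger codimension.
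\end{enumerate}
\end{Lemma}

\begin{Lemma}\label{lem:trace}
Let $X$, $X'$ be finitely generated equivariant modules.
\begin{enumerate}\itemsep=0pt
\item[$(a)$] $\Tr_X(k,t)=[X](k,t)\Tr_A(k,t)$, and
\[
\sum_q(-1)^q\Tr_{\Ext^q_A(X,X')}(k,t)=[X](k^{-1},t^{-1})\,[X'](k,t)\Tr_A(k,t).
\]
\item[$(b)$] For $1\ne k\in G$, the function $F_k$ is rational and vanishes at $1$. The numbers $c_k=\lim F_k(t)/(1-t)$ satisfy $c_k=-\theta(k)c_{k^{-1}}$.
\end{enumerate}
\end{Lemma}

Thus $k\ne1$ is a quasi-reflection exactly when $c_k\neq0$. If $\cd X\ge1$, then
\begin{equation}\label{eq:tau}
\tau_X(k)=[X](k,1)\,c_k\qquad(k\ne1).
\end{equation}

\subsection*{Proof of Theorem~\ref{thm:qr}}

For $0\ne x\in V$, the module $M_x=A/xA$ has projective dimension one and $e_1(M_x)=1$, so it is critical. Hence a nonzero homogeneous map from $M_x$ to a module of projective dimension at most one is injective.

Let $\Gamma\subseteq G$ act on $\C x$ by a character $\lambda$, so that $[M_x]=1-\lambda t$. Let $X$ be a finitely generated $\Gamma$-equivariant module with $\cd X\ge1$. The exact sequence
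\[
0\to\Hom_A(M_x,X)\to X\xrightarrow{\ \cdot x\ }X\otimes\lambda^{-1}\to\Ext^1_A(M_x,X)\to0
\]
gives
\begin{equation}\label{eq:euler}
\tau_{\Hom_A(M_x,X)}-\tau_{\Ext_A^1(M_x,X)}=(1-\lambda^{-1})\tau_X.
\end{equation}

\begin{Lemma}\label{lem:hom}
If $\lambda(k)\ne1$ and $\tau_X(k)\ne0$ for some $k\in\Gamma$, then $e_1(\Hom_A(M_x,X))>0$. If moreover $\Gamma$ is cyclic and $X$ embeds in a module of projective dimension at most one, then $X$ contains $M_x\otimes\mu$ for some character $\mu$ of $\Gamma$.
\end{Lemma}

\begin{proof}
By \eqref{eq:euler} at the identity, $\Hom$ and $\Ext^1$ have the same $e_1$. If it were zero, the left side of \eqref{eq:euler} would vanish at $k$. For the second claim, take a homogeneous $\Gamma$-eigenvector in $\Hom_A(M_x,X)$.
\end{proof}

Now let $g$, $x$ be as in the theorem. Put $M=M_x$, $E=\End_A(M)$ and $\eta=e_1(E)$. Since $\tau_M(g)=(1-\zeta)c_g\ne0$, Lemma~\ref{lem:hom} gives $\eta>0$. The ring $E$ is a graded domain and $M$ is a torsion-free left $E$-module. Any two nonzero graded left ideals of $E$ meet, since otherwise $\eta\ge2\eta$. So graded $E$-modules have a rank, and a module of rank $\rho$ has $e_1\ge\rho\eta$. In particular $M$ has finite rank. We also obtain:
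\begin{itemize}
\item[$(*)$] If $T\subseteq M$ is a graded $E$-submodule and $T'\subseteq T$ is a graded subspace with $e_1(T/T')=0$, then $T$ and $T'$ have the same annihilator in $A$.
\end{itemize}
Indeed, if a homogeneous $a$ kills $T'$, then $Ta$ is an $E$-submodule of $M$ with $e_1=0$, so it is zero.

Let $P$ be the annihilator of $M$. By $(*)$, every nonzero submodule of $M$ has annihilator $P$, so $P$ is prime. Evaluation on a maximal $E$-independent set of homogeneous elements embeds $A/P$ in a finite direct sum of copies of $M$. Hence $\cd A/P=1$.

\begin{Lemma}\label{lem:theta}
The action of $g$ on $M$ commutes with $E$. Let $\Gamma\subseteq G$ contain $g$, act on $\C x$ by $\lambda$, and commute with $E$. Then on $\Gamma$,
\[
\tau_{\Ext^1_A(M,M)}=\eta\theta,\qquad(1-\lambda^{-1})\tau_M=\eta(1-\theta).
\]
In particular $\theta(g)\ne1$, and each $k\in\Gamma$ with $\theta(k)\ne1$ is a quasi-reflection with root $x$.
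\end{Lemma}

\begin{proof}
Let $0\ne\phi\in E$ be homogeneous with $g\phi g^{-1}=\mu\phi$. As $\phi$ is injective and $\cd M/\phi M\ge2$, we get $\tau_M(g)=\mu\tau_M(g)$. So $\mu=1$, which proves the first claim.

Right multiplication by $x$ on $M$ is $E$-linear and kills the generator $\bar1$. Hence its cokernel $\Ext^1_A(M,M)$ has positive rank over $E$. The multiplicity space of some irreducible character $\chi$ in it therefore has $e_1\ge\eta$. But the whole cokernel has $e_1=\eta$ by \eqref{eq:euler}. Thus $\chi$ is linear and $\tau_{\Ext^1_A(M,M)}=\eta\chi$. Now \eqref{eq:tau} and \eqref{eq:euler} give
\begin{equation}\label{eq:c}
|1-\lambda(k)|^2c_k=\eta(1-\chi(k))\qquad(k\ne1).
\end{equation}
So $\chi(g)\ne1$. Whenever $\chi(k)\ne1$, we get $\theta(k)=-c_k/c_{k^{-1}}=\chi(k)$. These $k$ generate $\Gamma$, so $\chi=\theta$.
\end{proof}

This proves $(a)$. Let $H=\langle g\rangle$ have order $m$, and let $x'$ be any root of $g$, with character $\lambda'$. By Lemma~\ref{lem:hom}, $M_{x'}$ contains some $M\otimes\mu$, necessarily with quotient of codimension at least two. By $(*)$ the annihilators agree, which proves $(c)$. Also $\tau_{M_{x'}}=\mu\tau_M$, so
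\[
1-\lambda'(g)=\mu(g)(1-\zeta).
\]
Taking absolute values gives $\lambda'=\lambda^{\pm1}$. Hence $\lambda$ is faithful on $H$. If $\lambda'=\lambda$, then $\mu=1$.

Write $\theta|_H=\lambda^{-r}$ with $0<r<m$, and denote by $X^{(j)}$ the $\lambda^j$-eigenspace of an $H$-module $X$. Comparing coefficients in Lemma~\ref{lem:theta}, we find a number $\varepsilon\ge0$ such that
\begin{equation}\label{eq:weights}
e_1(M^{(j)})=\begin{cases}\varepsilon+\eta,& j=0,-1,\dots,1-r\quad(\textit{heavy weights}),\\ \varepsilon,& j=1,\dots,m-r\quad(\textit{light weights}).\end{cases}
\end{equation}
The same lemma gives $e_1(M^{(j+1)}/M^{(j)}x)=0$ for $j\not\equiv-r\pmod m$. Let $K_j\supseteq P\ne0$ be the annihilator of $M^{(j)}$ in $A$. We have $K_0\subseteq xA$ because $\bar1\in M^{(0)}$. By $(*)$,
\begin{equation}\label{eq:K}
xa\in K_j\iff a\in K_{j+1}\qquad(j\not\equiv-r).
\end{equation}
In particular $K_0=xK_1$.

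We use the following cancellation rule. If $w,w'\neq0$ are homogeneous of equal degree and $wK=w'K$ for a graded subspace $0\ne K\subseteq A$, then $w'\in\C w$. Indeed, $w^{-1}w'$ has an eigenvector in a nonzero graded component of $K$, and $A$ is a domain.

If $\lambda'=\lambda$, then $\mu=1$, and $(*)$ shows that $x$ and $x'$ define the same $K_j$. So $xK_1=x'K_1$ and $x'\in\C x$. Thus every eigenvalue $\ne1$ of a quasi-reflection is simple, and $g$ has type I or II.

Suppose $g$ has type II. The module $M_y$ has $m-r$ heavy weights, and $\tau_{M_y}=\mu\tau_M$. Hence $m=2r$ and $\theta(g)=-1$. If $r$ were odd, then $\theta(g^r)=-1$, and $g^r$ would be a quasi-reflection with a double eigenvalue $-1$. So $4\mid m$. If $m=4$, then \eqref{eq:K} gives
\[
K_0\cap K_{-1}=x(K_1\cap K_0)=x^2(K_2\cap K_1).
\]
Here $K_0\cap K_{-1}$ is the annihilator of the heavy weight spaces, and $K_1\cap K_2$ is that of the light ones. By $(*)$ these annihilators are the same for $M_y$. Hence $x^2(K_1\cap K_2)=y^2(K_1\cap K_2)$, and $y^2\in\C x^2$. Theorem~\ref{thm:qr} is proved.

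\subsection*{Proof of Theorem~\ref{thm:cyclic}}

Let $N$ be the group generated by the quasi-reflections with prime $P$. Fix one of them, $g$, and keep the notation $x$, $\zeta$, $M$, $E$, $\eta$.

Let $\bar A=A/P$. By the graded Goldie theorem \cite{GS}, inverting the homogeneous regular elements of $\bar A$ gives a graded simple artinian ring $\mathcal Q$. A finitely generated $\bar A$-module is torsion exactly when its codimension is at least two. Indeed, $\cd\bar A/c\bar A\ge2$ for homogeneous regular $c$, while a finite direct sum of copies of a non-torsion module contains $\bar A$. In particular, every proper graded quotient ring of $\bar A$ has codimension at least two.

\medskip\noindent\emph{Step 1: $N$ acts on $\mathcal Q$ by inner automorphisms.}
The critical module $M$ embeds in the graded simple $\mathcal Q$-module $L=M\otimes_{\bar A}\mathcal Q$. Put $D=\End_{\mathcal Q}(L)$. Let $0\ne d\in D$ be homogeneous, and put $M'=M\cap d^{-1}M$. Then $\Hom_A(M',M)$ contains $E+Ed$, and $\Hom_A(M',M)/E$ embeds in $\Ext^1_A(M/M',M)$, which has $e_1=0$. Hence $E\cap Ed\ne0$. So $D$ is the graded quotient ring of $E$, and $g$ commutes with $D$.

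Since $\mathcal Q$ is the ring of all $D$-linear endomorphisms of $L$, there is a unit $u_g\in\mathcal Q_0$ of finite order with
\[
g(v)=vu_g^{-1}\quad(v\in L),\qquad g(a)=u_gau_g^{-1}\quad(a\in\mathcal Q).
\]
Make this construction for each quasi-reflection $k$ with prime $P$ and each of its root lines. Let $\widetilde N\subset N\times\mathcal Q_0^\times$ be generated by the resulting pairs $(k,u_k)$. The kernel of $\widetilde N\to N$ consists of central units of $\mathcal Q$, so the centre of $\widetilde N$ has finite index. By Schur's theorem, the commutator subgroup is finite. As $\widetilde N$ has finitely many generators, all of finite order, it is finite. The kernel therefore consists of roots of unity in $\C$. We let $(k,u)\in\widetilde N$ act on $L$ by $v\mapsto vu^{-1}$.

\medskip\noindent\emph{Step 2: the stabilizer $H$ of $\C x$ in $N$ is cyclic.}
Let $k\in H$ have a lift $(k,u)$. The natural action of $k$ on $M$ extends to $L$, where it has the form $v\mapsto d(v)u^{-1}$ with $d\in D_0$. Both $k$ and $u$ have finite order, hence so does $d$, and $d\in\C$. Thus $H$ commutes with $E$, and Lemma~\ref{lem:theta} applies to $H$.

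Let $H_1=\ker\lambda$. By that lemma $\theta$ is trivial on $H_1$. So every element of $gH_1$ is a quasi-reflection with eigenvalue $\zeta$ on $x$. On $V/\C x$, such an element is either trivial or has the single nontrivial eigenvalue $\zeta^{-1}$, and the second case requires $\zeta\ne-1$. The determinants of $gH_1$ on $V/\C x$ form a coset of a subgroup of $\C^\times$, so the two cases cannot both occur.

Hence the trace on $V$ is constant on $gH_1$. Averaging over $H_1$ shows that $g$ has trace zero on $V/V^{H_1}$. This space is a quotient of $V/\C x$, and the eigenvalues just listed cannot sum to zero unless the space is zero. So $H_1=1$.

Replace $g$ by a generator of $H$, which is again a quasi-reflection with root $x$, and use the notation $\zeta$, $m$, $r$ for it. It remains to prove that $N=H$.

\medskip\noindent\emph{Step 3: if $g$ has type \textup{II}, no $k\in N$ maps $\C x$ to $\C y$.}
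Suppose $k$ does. Then $kHk^{-1}$ is the stabilizer of $\C y$ and contains $H$. So it equals $H$, and $kgk^{-1}=g^{-1}$. Put $\tilde g=(g,u_g)$ and let $\tilde k$ lift $k$. Then $\tilde k\tilde g\tilde k^{-1}=\xi\tilde g^{-1}$ on $L$, for a scalar $\xi$.

Let $X\subset L$ be the sum of the $\widetilde N$-translates of $M$. It is finitely generated and $X/M$ is torsion. By \eqref{eq:weights},
\[
\tau_X(\tilde g^{\pm1})=\tau_M(g^{\pm1})=\eta\sum_{j=0}^{r-1}\zeta^{\mp j}\ne0.
\]
Since $\tau_X$ is a class function, $\xi=\zeta^{1-r}$. Now $\zeta^r=-1$ and $r$ is even, so $\tilde k\tilde g^r\tilde k^{-1}=-\tilde g^r$.

Consider the virtual character $\Theta(g^j)=[X](\tilde g^j,1)$ of $H$. The last relation gives $\Theta(g^r)=0$. Also $\Theta(1)=0$, and $\Theta(g^j)=1-\zeta^j$ for odd $j$ by \eqref{eq:tau}. Thus $\Theta-(1-\lambda)$ vanishes wherever $\theta=-1$, so
\[
\Theta-(1-\lambda)=(1+\theta)\Phi
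\]
for a virtual character $\Phi$. This gives $\Phi(1)=0$ and $\Phi(g^r)=-1$. But the values of a virtual character at $1$ and at an involution have the same parity, a contradiction.

\medskip\noindent\emph{Step 4: reduction to two cases.}
We use the counting argument familiar from Frobenius groups. Put $H^*=H\setminus\ker\theta$. The roots of an element of $H^*$ lie in $\C x$ or, in type II, in $\C y$. An element of $kH^*k^{-1}$ has the root $k(x)$. By Step~3, the sets $kH^*k^{-1}$ for $k\in N/H$ are therefore disjoint.

Let $a=|\theta(H)|$ and $b=|\theta(N)|$, so $2\le a\le b$. The union of these sets has $(a-1)|N|/a$ elements. It lies in $N\cap\theta^{-1}(\theta(H)\setminus\{1\})$, which has $(a-1)|N|/b$ elements. Hence $a=b$, and the sets partition $N\setminus\ker\theta$. So the conjugates of $g$ generate $N$. Moreover, a class function on $N$ that vanishes on $\ker\theta$ has the same average over $N$ as over $H$.

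Suppose $N\ne H$. Since $\zeta$ is a simple eigenvalue, $x$ lies in an irreducible $N$-submodule $U\subseteq V$, and $\dim U\ge2$. Let $\chi$ be its character. Averaging $\chi\cdot(1-\theta^{\pm1})$ gives
\[
\langle\chi,1\rangle_H=\langle\chi,\theta\rangle_H=\langle\chi,\theta^{-1}\rangle_H.
\]
In type I, $\chi|_H=\lambda+\dim U-1$. Hence $\theta=\lambda=\theta^{-1}$ on $H$, and $m=2$.

In type II, $\theta$ does not occur in $V|_H$, so $U^H=0$ and $U=\C x\oplus\C y$. Averaging $|\chi|^2(1-\theta)$ gives
\[
1-\langle\chi\theta,\chi\rangle_N=2-\langle\chi\theta,\chi\rangle_H.
\]
Hence $\lambda\theta=\lambda^{-1}$, and $m=4$. Then $g^2$ is $-1$ on $U$ and trivial on an $N$-stable complement.

In both cases $m=2r$ with $r\le2$, and $g^2$ is central in $N$. To exclude these cases we work in codimension two.

\begin{Lemma}\label{lem:two}
Let $g$ have order $2$, or type \textup{II} and order $4$. Put $u=u_g$ and $\Lambda=\bar A+\bar Au^2\subset\mathcal Q$. Then $(\Lambda+\Lambda u)/\Lambda$ has codimension at least three.
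\end{Lemma}

\begin{proof}
Let $B=A\rtimes H$. Equivariant modules are right $B$-modules via $v\cdot k=k^{-1}(v)$, and $\Ext_B=(\Ext_A)^H$. For $j\in\mathbb Z/m$, let $\pi_j\colon B\to\mathcal Q$ extend $A\to\mathcal Q$ by $g\mapsto\zeta^{-j}u$. Its kernel $I_j$ is the annihilator of $M\otimes\lambda^j$.

Choose a homogeneous regular $c\in\bar A$ with $b=uc\in\bar A$, and lift $b$, $c$ to $A$. The element $\zeta^igc-b$ lies in $I_i$, and $\pi_j$ maps it to $(\zeta^{i-j}-1)b$. Hence $\cd B/(I_i+I_j)\ge2$ for $i\ne j$.

Put $J=I_0+I_r$ and $Y=B/J$. The maps $\pi_0$ and $\pi_r$ agree on $A\rtimes\langle g^2\rangle$ and are opposite on $g$. So $\pi_0(I_r)\subseteq\Lambda$, and $(\Lambda+\Lambda u)/\Lambda$ is a quotient of $Y$. It suffices to prove $e_2(Y)=0$.

\smallskip
(1) \emph{We have $\cd I_j/I_j^2\ge3$.} By twisting, it is enough to treat $I=I_0$. Since $B$ commutes with $E$, there is an exact sequence of $B$-modules
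\[
0\to B/I\to M^{\oplus\rho}\to T\to0.
\]
Lemma~\ref{lem:theta} gives $e_1(\Ext^1_B(M,M))=0$. By Lemma~\ref{lem:ext}$(b)$, the same holds for $\Ext^1_B(M',M)$ for each $B$-submodule $M'\subseteq M$. Filtering $B/I$, we get the same for $\Ext^1_B(B/I,M)=\Hom_B(I,M)$. This is a torsion-free $E$-module, so it is zero. Consequently every right module map $I\to B$ has image in $I$.

Write $I/I^2=F/F'$ with $F$ a finitely generated free $B$-module. Every map $I\to F$ has image in $FI\subseteq F'$. Since $M$ has projective dimension one, it follows that
\[
\Hom_B(I,I/I^2)\hookrightarrow\Ext^1_B(I,F')\cong\Ext^2_B(B/I,F')\cong\Ext^3_B(T,F').
\]
The last space has codimension at least three. The first contains $B/\mathfrak a$, where $\mathfrak a$ is the left annihilator of $I/I^2$. As $I/I^2$ is a finitely generated left $B/\mathfrak a$-module, (1) follows.

\smallskip
(2) \emph{The Euler form.} For finitely generated $B$-modules of codimension at least two, put
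\[
\langle X,X'\rangle=\sum_{q=0}^2(-1)^qe_2\big(\Ext^q_B(X,X')\big).
\]
By (1), $\Ext^1_B(Y,Y)=\Hom_B(J/J^2,Y)$ has codimension at least three. Therefore
\begin{equation}\label{eq:pos}
\langle Y,Y\rangle\ge e_2(Y).
\end{equation}

The groups $\Ext^q$ with $q\ge3$ have $e_2=0$, so the form is computed by averaging Lemma~\ref{lem:trace}$(a)$ over $H$. The identity contributes zero. So does each quasi-reflection $k$, because $[X](k^{-1},1)=[X'](k,1)=0$ by \eqref{eq:tau}. If $m=2$ the form vanishes, and \eqref{eq:pos} finishes the proof.

Let $m=4$. Then $c_{g^2}=0$ by \eqref{eq:c}, so $\gamma=\lim F_{g^2}(t)/(1-t)^2$ is finite, and
\begin{equation}\label{eq:form}
\langle X,X'\rangle=\tfrac14\gamma\,n_Xn_{X'},\qquad\text{where } n_X=[X](g^2,1).
\end{equation}

\smallskip
(3) \emph{A test module.} Scale $y$ so that $x^2=y^2$, and put $Z=A/(xA+yA)$. Left multiplication by $y$ and by $x$ defines nonzero, hence injective, maps
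\begin{equation}\label{eq:xy}
M_y\otimes\lambda^{-1}\to M_x,\qquad M_x\otimes\lambda\to M_y,
\end{equation}
each with cokernel $Z$. Thus $Z$ has projective dimension at most two, and
\[
[Z]=1-(\lambda+\lambda^{-1})t+\lambda^2t^2.
\]
So $Z$ is critical of codimension two, and $n_Z=4$. By \eqref{eq:xy}, $Z$ is killed by $I_0$ and $I_1$, and $M$ has an infinite descending chain whose factors are alternately $Z$ and $Z\otimes\lambda^{-1}$.

We claim that no twist $Z\otimes\lambda^j$ is killed by $J$. Otherwise $Z$ is killed by $I_2$ or by $I_3$. Then $I_i$ kills both $Z$ and $Z\otimes\lambda^{-1}$, where $i=1$ or $i=3$ respectively. Hence $e_2(M/MI_i^s)\ge s$ for all $s$. But (1) gives $e_2(M/MI_i^s)=e_2(M/MI_i)$, which is finite because $i\ne0$. This proves the claim.

The same claim holds for the critical left module $Z^\circ=A/(Ax+Ay)$. To see this by symmetry, we check that the left-hand construction produces the same ideals. The element $x$ is not a unit of $\mathcal Q$, so $\bar A/\bar Ax$ is not torsion. It is a quotient of the critical module $A/Ax$, so the two coincide. Thus the prime attached to $g$ on the left contains $P$, and hence equals $P$. The unit attached to $g$ on the left induces the same automorphism of $\mathcal Q$ as $u$, so it differs from $u$ by a fourth root of unity. We therefore get the ideals $I_j$ again, in the same pairs $\{I_j,I_{j+2}\}$.

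\smallskip
(4) \emph{Conclusion.} By (3), no map $Z\otimes\lambda^j\to Y$ is injective. So all such maps land in the largest submodule of $Y$ of codimension at least three, and $e_2(\Hom_B(Z\otimes\lambda^j,Y))=0$.

Next, \eqref{eq:xy} gives the free resolution $0\to A\to A^2\to A\to Z\to0$, with maps $(x,-y)^{\mathsf T}$ and $(x,y)$. It identifies $\Ext^2_B(Z\otimes\lambda^j,Y)$ with $Z'/JZ'$ for a twist $Z'$ of $Z^\circ$. This is a proper quotient of a critical module, so it also has $e_2=0$.

By \eqref{eq:form}, $(-1)^j\gamma n_Y=\langle Z\otimes\lambda^j,Y\rangle\le0$ for all $j$. Hence $\gamma n_Y=0$, and $e_2(Y)=0$ by \eqref{eq:pos}.
\end{proof}

\noindent\emph{Step 5: end of the proof.}
Let $(g',u')$ be a conjugate of $(g,u)$ in $\widetilde N$. Since $g^2$ is central in $N$, conjugation by $\widetilde N$ multiplies $u^2$ by scalars, and so preserves $\Lambda$. By Lemma~\ref{lem:two}, $\cd(\Lambda+\Lambda u')/\Lambda\ge3$. As $M=\bar1\cdot\Lambda$, the module $(M+Mu')/M$ also has codimension at least three.

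By Lemma~\ref{lem:ext}$(c)$, $M$ is a direct summand of $M+Mu'$. Since $L$ is torsion-free, $Mu'\subseteq M$. Thus $u'$ preserves the degree zero part $\C\bar1$ of $M$, and $\bar1\cdot g'(x)=\bar1\cdot u'xu'^{-1}=0$. So $g'(x)\in\C x$, that is, $g'\in H$. The conjugates of $g$ generate $N$, so $N=H$. Theorem~\ref{thm:cyclic} is proved.

\subsection*{Proof of Theorem~\ref{thm:main}: $(i)$ implies $(ii)$}

By \cite[Lemmas~1.10 and~1.11]{KKZ1}, $A^G$ has finite global dimension if and only if $A$ is a free right $A^G$-module. Assume this.

Let $U$ be a finite-dimensional $G$-module with character $\chi$. The graded $A^G$-module $(U\otimes A)^G$ is projective, hence free. Lemma~\ref{lem:trace} shows that $\lim h_{X^G}/h_A=[X](1,1)/|G|$ for every finitely generated equivariant $X$. So the rank of $(U\otimes A)^G$ is $\dim U$. Let $X_U$ be the cokernel of the multiplication map
\[
(U\otimes A)^G\otimes_{A^G}A\longrightarrow U\otimes A.
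\]
Then $X_U^G=0$, so $\cd X_U\ge1$. The two free modules have equal rank, so the map is injective. Thus $X_U$ has projective dimension at most one, and
\[
\tau_{X_U}(k)=(\chi(k)-\dim U)\,c_k\qquad(k\ne1).
\]
We shall sum traces over a module without invariants, a device also used in \cite[Lemma~3.6]{LZ}.

Let $G'$ be the normal subgroup generated by the quasi-reflections, and take $U=\C[G/G']$. Then $\tau_{X_U}(k)=0$ for $k\ne1$, so $e_1(X_U)=|G|\,e_1(X_U^G)=0$. By Lemma~\ref{lem:ext}$(c)$, $X_U=0$. In degree zero this says $U=U^G$. So $G=G'$.

It remains to show that each quasi-reflection in $G$ is a reflection or a mystic reflection. Let $P$ be its prime, and let $H=\langle g\rangle$ be the cyclic group of Theorem~\ref{thm:cyclic}. We use the earlier notation for $g$.

\begin{Lemma}\label{lem:light}
The light weight spaces of $M$ are zero.
\end{Lemma}

\begin{proof}
Put $X=X_V$, and let $X[P]$ be the submodule of elements killed by $P$. Since $\tau_X(g)\ne0$, Lemma~\ref{lem:hom} shows that $X[P]$ contains some $M\otimes\mu$.

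The sum of the $X[P']$ over the distinct conjugates $P'$ of $P$ is direct. Indeed, the intersection of $X[P]$ with the sum of the others is killed by an ideal strictly larger than $P$. It thus has codimension at least two, and vanishes by Lemma~\ref{lem:ext}$(c)$. Since $X^G=0$, the stabilizer $G_P$ of $P$ therefore has no invariants in $X[P]$. Hence
\[
\sum_{k\in G_P}\tau_{X[P]}(k)=0.
\]
Suppose $k\ne1$ contributes to this sum. Then $k$ is a quasi-reflection by \eqref{eq:tau}, and Lemma~\ref{lem:hom} embeds $M_{x'}$ in $X[P]$ for a root $x'$ of $k$. So $P\subseteq P_k$, whence $P=P_k$ and $k\in H$.

The sum may thus be taken over $H$, which gives $e_1(X[P]^H)=0$. So some weight space of $M$ has $e_1=0$, and $\varepsilon=0$ in \eqref{eq:weights}. The weight spaces are $E$-submodules of $M$, so the light ones vanish.
\end{proof}

The lemma says that $A^{(j)}=xA^{(j-1)}$ for $1\le j\le m-r$. In type I this gives $V^gx\subseteq xV$, so $Vx=xV$. All nontrivial elements of $H$ are then reflections of $A$.

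In type II the lemma applies to $y$ as well. Putting $R=A^H$, we get
\[
A^{(j)}=x^jR,\qquad A^{(-j)}=y^jR\qquad(0\le j\le r).
\]
Since $A^{(r)}=A^{(-r)}$, we may scale $y$ so that $x^r=y^r$. The inclusions $Rx\subseteq xR$ and $Ry\subseteq yR$ are equalities by Hilbert series. Left multiplication therefore embeds the ring $R/xyR=M^{(0)}$ in $E$, so this ring is a domain.

The image of $yx$ in it is nonzero. Otherwise $yx\in\C xy$, so that $(x^{-1}y)^r$ is a scalar in the quotient division ring of $A$, which forces $y\in\C x$. Hence
\[
Z=A/(xA+yA)=R/(xyR+yxR)
\]
has Hilbert series $(1-t^2)^2h_R(t)$. On the other hand, $h_A=(1+t)(1+t+\dots+t^{r-1})h_R$. Thus
\[
[Z](1,t)=\frac{(1-t)^2(1-t^2)}{1-t^r}.
\]
This must be a Laurent polynomial, so $r=2$. Therefore $g$ and $g^{-1}$ are mystic reflections, and by Theorem~\ref{thm:qr}$(a)$ they are the only quasi-reflections in $H$. This proves $(ii)$.

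\subsection*{Proof of Theorem~\ref{thm:main}: $(ii)$ implies $(iii)$}

The decomposition constructed here generalizes the block-circle decomposition of \cite{KKZ2}. Fix a $G$-invariant positive definite Hermitian form on $V$.

Let $g$ be a mystic reflection. Call $U=\C x\oplus\C y$ its \emph{plane}, so that $V^g=U^\perp$. Then $UA=AU$, and $w=x^2$ is a normal element. The maps \eqref{eq:xy} show that $xA\cap yA=wA$ and that $A/UA$ is a critical module. Nonzero endomorphisms of a critical module are injective, so the ring $A/UA$ is a domain. For the same reason, $A/vA$ is a domain for each normal $0\ne v\in V$.

The elements $p=x+y$ and $q=x-y$ anticommute. The kernel of $U\otimes U\to A$ contains no tensor of rank one, so it is one-dimensional, spanned by $p\otimes q+q\otimes p$. The lines $\C p$ and $\C q$ thus depend only on $U$. We call them the \emph{axes} of $U$. They are interchanged by $g$.

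\begin{Lemma}\label{lem:normal}
Let $f\notin UA$ be a homogeneous normal element of degree at most two. Then $g^2(f)=f$.
\end{Lemma}

\begin{proof}
Define the automorphism $\phi$ by $fa=\phi(a)f$. Since $A/UA$ is a domain, $\phi(U)=U$. Write $f=\sum_{j\in\mathbb Z/4}f_j$ with $g(f_j)=\mathbf i^jf_j$. As the degree is at most two, $f_1\in xA$, $f_{-1}\in yA$ and $f_2\in\C w$. Hence $f_0\notin UA$.

Let $\phi(x)=\alpha x+\beta y$. The weight $-1$ part of $fx=\phi(x)f$ gives $\beta yf_0=(1-\alpha)f_2x\in\C y^2x$. So $\beta f_0\in UA$, and $\beta=0$. Likewise $\phi(y)=\alpha'y$ with $\alpha'\neq0$.

Now $\alpha'yf_1=f_1y$ lies in $xA\cap yA=y^2A$. So $f_1\in xA\cap yA=wA$, and degree and weight force $f_1=0$. In the same way $f_{-1}=0$.
\end{proof}

\begin{Lemma}\label{lem:axes}
Let $U\ne U'$ be planes of mystic reflections in $G$.
\begin{enumerate}\itemsep=0pt
\item[$(a)$] Each axis of $U'$ is an axis of $U$ or is orthogonal to $U$.
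\item[$(b)$] For any plane $U$, a normal element $0\ne v\in V$ spans an axis of $U$ or is orthogonal to $U$.
\end{enumerate}
\end{Lemma}

\begin{proof}
$(a)$ Let $x'$, $y'$, $w'$ belong to $U'$. If $w'\in UA$, then $x',y'\in U$ because $A/UA$ is a domain. So $w'\notin UA$, and $g^2(w')=w'$. Since $A/U'A$ is a domain, $g^2(x')$ and $g^2(y')$ lie in $U'$. Thus $g^2$ preserves $U'$.

Hence either $U'\perp U$, or $U'=\C u\oplus\C v$ with $u\in U$ and $v\perp U$. In the second case the nondegenerate symmetric relation on $U'$ is an eigenvector of $g^2$. It is therefore $uv+vu=0$, or $\alpha u^2+\beta v^2=0$ with $\alpha\beta\ne0$. The latter would give $v^2\in UA$, which is impossible. So the axes of $U'$ are $\C v$ and $\C u=U\cap U'$. By symmetry, $U\cap U'$ is also an axis of $U$.

$(b)$ If $v\notin U$, apply Lemma~\ref{lem:normal}. If $v\in U$, then $x$ and $y$ are linearly dependent, and not both zero, in the domain $A/vA$. As $x^2=y^2$, we get $x=\pm y$ there. So $v$ spans an axis.
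\end{proof}

Form the graph whose vertices are the axes, and whose edges are the planes, of the mystic reflections in $G$. By Lemma~\ref{lem:axes}$(a)$, orthogonal projection to a plane kills all axes but its own two. So the axes are linearly independent, and a mystic reflection fixes all axes outside its plane.

Suppose the root of a reflection in $G$ spans an axis of $U$. The reflection preserves $U$, hence also the other axis of $U$, and it fixes $U^\perp$. So it acts diagonally on the axes. By Lemma~\ref{lem:axes}$(b)$, every other reflection has its root orthogonal to all axes.

We obtain mutually orthogonal subspaces $V_i$, and a decomposition $G=\prod G_i$ in which $G_i$ fixes $V_i^\perp$. There is one factor for each connected component of the graph, and one for each irreducible constituent of the group generated by the remaining reflections. Each $V_i$ is spanned by planes or by normal elements, so $V_iA=AV_i$.

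\emph{Factors coming from the graph.} Choose vectors $x_1,\dots,x_n$ spanning the axes of a component. The group $G_i$ is generated by diagonal reflections and by elements of the form
\[
x_a\mapsto\epsilon x_b,\qquad x_b\mapsto-\epsilon^{-1}x_a.
\]
Rescale the basis so that $\epsilon=1$ occurs along each edge of a spanning tree. These elements generate $W_{\{\pm1\},\{1\}}$. In particular $G_i$ induces the full symmetric group on the axes, so all pairs $x_a$, $x_b$ with $a\ne b$ anticommute.

Let $\mathcal C$ be generated by the nonzero matrix entries of the generators, and let $\mathcal C'$ be generated by the determinants of the diagonal generators. For each such entry $\epsilon$, the group $G_i$ contains $\operatorname{diag}(\epsilon,\epsilon^{-1},1,\dots,1)$ and its permutations. To obtain it, divide a mystic generator by the corresponding element with $\epsilon=1$, or take the commutator of a diagonal generator with such an element. Hence $\mathcal C$ is finite, and $G_i$ contains every element of $\mathcal C^n$ with determinant in $\mathcal C'$. So $G_i=W_{\mathcal C,\mathcal C'}$, and we have a mystic block.

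\emph{The remaining factors.} We must show that $V_i$ generates a commutative algebra. Let $v$, $v'$ be roots of reflections of $A$ in $G_i$ that are neither proportional nor orthogonal. Since $v$ is normal and $A/v'A$ is a domain, $vv'=\alpha v'v$ for a scalar $\alpha$. The reflection with root $v$ sends $v'$ to $v'+cv$ with $c\ne0$. Applying it to this relation gives $\alpha=1$.

So $v$ commutes with the span $V'$ of those roots that are not orthogonal to $v$. A reflection with root in $V'$ preserves $V'$, and so does a reflection fixing $v$. By irreducibility $V'=V_i$. The roots span $V_i$, so we have a classical block. This proves $(iii)$.

\subsection*{Proof of Theorem~\ref{thm:main2} and end of the proof of Theorem~\ref{thm:main}}

Assume $(iii)$. For each block, $S_i^{G_i}$ is a polynomial ring whose degrees are those of the partner. This is \cite{ST,Ch} for classical blocks, and \cite[Theorems~2.5 and~2.6]{BB2} for mystic ones. So $S_i$ is free over $S_i^{G_i}$, and $S_i\cong C_i\otimes S_i^{G_i}$. Hence $C=C_1\otimes\dots\otimes C_l$ has Hilbert series $\prod(1-t^{d_i})/(1-t)$. Its dimension is $\prod d_i=|W|=|G|$.

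The group $G_i$ acts trivially on the generators of the algebra $A/V_iA$, so $A=A^{G_i}+V_iA$. By induction on degree,
\[
A=S_iA^{G_i}=C_iA^{G_i},
\]
where $S_i$ and $C_i$ stand for their images in $A$. Taking invariants of $G_1\times\dots\times G_{i-1}$, which fixes $C_i$ pointwise, we get
\[
A^{G_1\times\dots\times G_{i-1}}=C_iA^{G_1\times\dots\times G_i}.
\]
So the equivariant map $C\otimes A^G\to A$ is surjective.

Since $h_A/h_{A^G}\to|G|=\dim C$ as $t\to1^-$, the kernel has Hilbert series $o(h_{A^G})$. A nonzero kernel would contain a copy of the domain $A^G$, so the map is bijective. Thus $A$ is free over $A^G$, which gives $(i)$ and the formula for $h_{A^G}$.

Finally, the group algebra of a mystic group is isomorphic to that of its partner \cite[Theorem~2.8]{BB2}, so $\C G\cong\C W$. Both main theorems are proved.

\subsection*{Proof of Corollaries~\ref{cor:list} and~\ref{cor:rigid}}

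Necessity in Corollary~\ref{cor:list} is Theorem~\ref{thm:main}. Conversely, a product of blocks acts on the skew polynomial ring $S(V^G)\otimes S_1\otimes\dots\otimes S_l$, and $(iii)$ holds for this action.

For Corollary~\ref{cor:rigid}, note that a nontrivial reflection group contains a reflection or a mystic reflection. The first gives $\dim V-1$ independent quadratic relations, from $xV=Vx$. The second gives $2(\dim V-2)+1\ge\dim V-1$ of them.

\section{Appendix}

We prove the two general lemmas stated at the beginning of Section~3.

\begin{proof}[Proof of Lemma~\ref{lem:ext}]
A finite free resolution gives $h_X=[X](1,t)\,h_A$, with $[X](1,t)\in\mathbb Z[t^{\pm1}]$. The order of the pole of $h_X$ at $1$ is $\GK X$ \cite[Corollary~2.2]{SZ}. By the Cohen--Macaulay property, $[X](1,t)$ vanishes at $1$ to order exactly $j(X)$. This proves $(a)$.

The space $\Ext^q_A(X,X')$ is a subquotient of a finite direct sum of shifts of $X'$, so its codimension is at least $\cd X'$. The module $\Ext^q_A(X,A)$ vanishes for $q<j(X)$, and has codimension at least $q$ by the Auslander condition. This gives the rest of $(b)$, and also $(c)$, when $X'$ is free. In general, write $X'=F/X''$ with $F$ free, and use induction on projective dimension with the exact sequence
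\[
\Ext^q_A(X,F)\to\Ext^q_A(X,X')\to\Ext^{q+1}_A(X,X'').
\]

In $(d)$, a nonzero submodule has codimension exactly $p$, by $(c)$ with $q=0$. By $(a)$ its $e_p$ is a positive integer, hence equals $1$. So the quotient has $e_p=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trace}]
The minimal free resolution of $X$ can be chosen equivariant, with terms $\Tor^A_q(X,\C)\otimes A$. Taking alternating traces, before and after applying $\Hom_A(-,X')$, gives $(a)$. The first formula is due to Jing and Zhang \cite{JiZ}.

In particular $\Tr_A(k,t)=1/[\C](k,t)$, so $F_k$ is rational. Let $x$ be a root of $k\ne1$ with eigenvalue $\zeta$. As in \cite[Proposition~1.8]{KKZ1}, we compare the trace of $k$ on $A/xA$ with the Hilbert series of $A/xA$. This gives $|1-\zeta t|\,|F_k(t)|\le1-t$ for $0<t<1$, so $F_k(1)=0$.

Finally, apply $(a)$ with $X=\C$ and $X'=A$. We get
\[
\frac{\Tr_A(k,t)}{\Tr_A(k^{-1},t^{-1})}=\pm\theta(k)t^{-\ell},
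\]
where the sign and the integer $\ell$ do not depend on $k$. Dividing by the same identity for $k=1$ gives $F_k(t)=\theta(k)F_{k^{-1}}(t^{-1})$. Hence $c_k=-\theta(k)c_{k^{-1}}$.
\end{proof}

\end{document}
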